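# The strong Hele-Shaw limit and non-mixing for multi-species tissue growth in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bubba, Perthame, Pouchol and Schmidtchen proved that, in one dimension and for well-prepared BV data, both densities of a two-species tissue model converge strongly in the incompressible limit, and that segregation survives the limit. We prove this in every dimension, for any number of species and for arbitrary weak solutions with bounded, compactly supported data. Cross-reactions are allowed in the convergence result. The main step is of independent interest: every compactly supported porous medium or Hele-Shaw solution with a bounded measurable growth rate has a unique Lagrangian flow, and this flow is essentially injective.

## 1. Results

On $(0,T)\times\mathbb R^d$ consider
$$\partial_tu_i=\operatorname{div}(u_i\nabla p)+\sum_{j=1}^NA_{ij}(p)u_j,\qquad n=\sum_{i=1}^Nu_i,\tag{1}$$
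with $A$ continuous on $[0,\infty)$ and with the law of state
$$p=n^\gamma\quad(1<\gamma<\infty),\qquad\text{or}\qquad n\le1,\quad p\ge0,\quad p(1-n)=0\quad(\gamma=\infty).\tag{2}$$
A *weak solution* is a distributional solution with $0\le u_i\in L^\infty(0,T;L^1\cap L^\infty)$ and $p\in L^\infty\cap L^2(0,T;H^1)$. Densities are always taken weakly continuous in time, and a superscript $0$ denotes the initial value. We write $g_j=\sum_iA_{ij}$.

### Previous results

- **One dimension.** Bubba, Perthame, Pouchol and Schmidtchen [BPPS] treat $d=1$, $N=2$. They prove strong convergence as $\gamma\to\infty$, the complementarity relation and, without cross-reactions, segregation. They assume decreasing rates, $g_1(0)=g_2(0)$, uniform BV bounds on the initial densities and fractions, and a uniform $L^1$ bound on $\partial_x^2p_\gamma^0$.
- **Any dimension, weak convergence.** Liu and Xu [LX], Jacobs [J1] and David [D] obtain the limit equations through strong compactness of the pressure gradient. The species converge only weakly, which does not preserve segregation.
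- **Any dimension, special solutions.** Jacobs [J2] constructs Lagrangian, non-mixing solutions when there are no cross-reactions and the data satisfy an Aronson–Bénilan bound. For $\gamma=\infty$ he also requires $n^0\in\{0,1\}$, a logarithmic integrability condition on $1/p^0$, and $\inf(\frac12g_j-pg_j')>0$, which forces $g_j(0)>0$. To my knowledge this is the best previous result on the individual species for $d\ge2$.

### New results

**Theorem 1 (strong limit).** Let $d,N\ge1$ and let each $g_j$ be nonincreasing. Let $(u_\gamma,p_\gamma)$ be any weak solutions of (1)–(2), for a sequence of finite $\gamma\to\infty$. Assume that the data are supported in a fixed ball, that $p_\gamma^0$ is uniformly bounded, and that $u_\gamma^0\to u^0$ in $L^1$. Then, along a subsequence,
$$u_\gamma\to u\ \text{ in }C([0,T];L^q)\ \text{ for all }1\le q<\infty,\qquad p_\gamma\to p\ \text{ in }L^2(0,T;H^1).$$
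The limit is a compactly supported weak solution for $\gamma=\infty$ with datum $u^0$, and
$$p\Big(\Delta p+\sum_jg_j(p)u_j\Big)=0\quad\text{in }\mathcal D'.$$

For existence at fixed $\gamma$, which covers the system of [BPPS] in every dimension, see [J1].

The second theorem concerns the total density alone. A *Darcy pair* of exponent $\gamma\in(1,\infty]$ consists of nonnegative functions $n\in L^\infty$ and $p\in L^2(0,T;H^1)$, supported in some $[0,T]\times B_L$, that satisfy (2) and
$$\partial_tn+\operatorname{div}(nb)=Rn,\qquad b=-\nabla p,\qquad |R|\le M.$$
Here $R(t,x)$ is merely measurable and may change sign. We fix Borel representatives throughout.

**Theorem 2 (flow).** Every Darcy pair has a Borel map $X:[0,T]\times\mathbb R^d\to\mathbb R^d$ with the following properties.

(a) For $n^0$-a.e. $x$, $X(\cdot,x)$ is an integral curve of $b$ starting at $x$. The density $m(t)=X(t)_\#n^0$ satisfies $e^{-Mt}n\le m\le e^{Mt}n$. Up to $n^0$-null sets, $X$ is the only flow of $b$ with $X(t)_\#n^0\le Cn(t)$. Each $X(t,\cdot)$ is injective outside an $n^0$-null set.

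(b) Let $\hat A(t,x)$ be a bounded measurable matrix. Let $u$ be any distributional solution of $\partial_tu_i+\operatorname{div}(u_ib)=(\hat Au)_i$ with $|u|\le Cn$. Then, for every $t$ and $n^0$-a.e. $x$,
$$\frac um\big(t,X(t,x)\big)=Z(t,x)\frac{u^0(x)}{n^0(x)},\qquad \partial_tZ=\hat A(t,X)Z,\quad Z(0,x)=I.\tag{3}$$

If $\hat A$ is diagonal, so is $Z$. This gives the following.

**Corollary 3 (no weak solution mixes).** Let $1<\gamma\le\infty$ and let $A$ be diagonal. If $u_i^0u_j^0=0$, then every compactly supported weak solution of (1)–(2) satisfies $u_i(t)u_j(t)=0$ a.e., for every $t$.

Thus the restrictions of [BPPS] on the dimension, the number of species, the regularity of the data and the values $g_j(0)$ are all removed.

Compared with [J2], the Lagrangian description holds for *every* weak solution and allows cross-reactions, unsaturated regions $0<n<1$, rough data and rates of either sign. In particular, no sign condition on the rates is needed for non-mixing. Since $R$ and $\hat A$ are arbitrary, Theorem 2 also covers rates that depend on nutrients.

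Like [BPPS] and [D], and unlike [J2], we assume compact support. We do not prove uniqueness for the nonlinear system, so Theorem 1 retains a subsequence.

### Method

For $\gamma=\infty$, $Db$ is a singular integral of the measure $\Delta p$. Flows of such fields can be non-unique [N]. We show that the solution looks like a planar front at almost every point of the singular part of $\Delta p$. This uses the classical reduction to an obstacle problem; see [MPQ], and [CKM] for recent work on the geometry of Hele-Shaw flows.

A planar front never separates two particles. It brings them closer only by raising the density around them. We build this observation into the logarithmic estimates of Crippa–De Lellis [CDL] and Bouchut–Crippa [BC], by adding to the logarithm of the distance a multiple of the density averaged at that distance. Weights of a different kind appear in [BJ].

### Standard tools

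We write $\langle f\rangle_B$ for the average over $B$, $\|\nu\|$ for the total variation of a measure, and $\nu^s$ for its singular part. For a measure $\eta$ on paths, $\eta_t$ is its image under $\xi\mapsto\xi(t)$.

**(T1) Superposition** [AGS, Theorem 8.2.1]. Let $m\ge0$ be an integrable solution of $\partial_tm+\operatorname{div}(mb)=0$ with $\iint m|b|^2<\infty$. Then $m(t)\,dx=\eta_t$ for a finite measure $\eta$ concentrated on absolutely continuous integral curves of $b$.

**(T2) Maximal inequalities** [S]. Let $\Gamma$ be the fundamental solution of $\Delta$, let $\mathcal M$ be the centred maximal operator, and set
$$\mathcal T\nu(x)=\mathcal M\nu(x)+\sup_{r>0}\Big|\int_{|x-y|\ge r}D^2\Gamma(x-y)\,d\nu(y)\Big|.$$
Then $\mathcal M$ is bounded on $L^2$, and $\lambda|\{\mathcal T\nu>\lambda\}|\le C_d\|\nu\|$. Since $\mathcal T$ maps $C_c^\infty$ into $L^\infty$, approximating the absolutely continuous part gives
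$$\limsup_{\lambda\to\infty}\lambda|\{\mathcal T\nu>\lambda\}|\le C_d\|\nu^s\|.$$

**(T3) Obstacle problem** (Weiss, Caffarelli; see [PSU, Chapter 3]). Let $W\ge0$ solve $\Delta W=c\mathbf 1_{W>0}$, with $c>0$ and $W(0)=0$. Then
$$\mathcal W(r,W)=r^{-d-2}\int_{B_r}(|\nabla W|^2+2cW)-2r^{-d-3}\int_{\partial B_r}W^2$$
is nondecreasing in $r$. If it is constant on $(0,r]$, then $W$ is 2-homogeneous in $B_r$. The 2-homogeneous solutions are $0$, the functions $\frac c2(z\cdot e)_+^2$ with $|e|=1$, and nonzero quadratic polynomials. On these three classes $\mathcal W$ equals $0$, $\omega$ and $2\omega$, where $\omega=\omega(c,d)>0$.

**(T4) Porous medium equation.** Consider $\partial_tn=\frac\gamma{\gamma+1}\Delta n^{\gamma+1}+f$.

- Bounded integrable solutions of finite energy, on $\mathbb R^d$ or a torus, satisfy [V]
$$\|(n-\tilde n)_+(t)\|_1\le\|(n^0-\tilde n^0)_+\|_1+\int_0^t\|(f-\tilde f)_+\|_1.$$
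- For $t>0$, bounded solutions have a local modulus of continuity that depends only on $d$, $\gamma$ and bounds for $n$ and $f$ [DiB].
- For $f=0$, nonnegative continuous distributional solutions on $\mathbb R^d$ are determined by their weak initial trace [DK].

**(T5) Maximal regularity** [LSU]. On a torus, if $z(0)=0$ and $1<q<\infty$, then
$$\|\partial_tz\|_q+k\|\Delta z\|_q\le C_q\|\partial_tz-k\Delta z\|_q$$
in space-time norms, with $C_q$ independent of $k>0$.

## 2. Reduction of Theorem 2 to pairs of trajectories

Fix a Darcy pair with $n^0\not\equiv0$. Call a finite measure $\eta$ on integral curves of $b$ *admissible* if $\eta_t\le Cn(t)\,dx$ for all $t$. Almost every curve then spends zero time in any given null set of space-time.

**Proposition 4.** Let $\eta$ be admissible, and let $\pi$ be a measure on pairs of curves with both marginals equal to $\eta$. Then $\pi$-a.e. pair of curves that meet at some time in $[0,T]$ coincide on $[0,T]$.

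This is proved in Section 3 for finite $\gamma$, and in Sections 4–5 for $\gamma=\infty$.

*Proof of Theorem 2.* We follow Ambrosio's disintegration argument [A].

*Step 1: a conserved density.* Let a subscript $\varepsilon$ denote spatial mollification of $n$, $nb$ and $Rn$ with the kernel $ce^{-\sqrt{1+|x|^2}}$ at scale $\varepsilon$. Since $n$ has compact support and mass bounded below, $b^\varepsilon=(nb)_\varepsilon/n_\varepsilon$ lies in $L^1(0,T;W^{1,\infty})$. Solve
$$\partial_t\vartheta^\varepsilon+b^\varepsilon\cdot\nabla\vartheta^\varepsilon=-\frac{(Rn)_\varepsilon}{n_\varepsilon}\vartheta^\varepsilon,\qquad\vartheta^\varepsilon(0)=1.$$
Then $e^{-Mt}\le\vartheta^\varepsilon\le e^{Mt}$ and $\partial_t(\vartheta^\varepsilon n_\varepsilon)+\operatorname{div}(\vartheta^\varepsilon(nb)_\varepsilon)=0$. If $\vartheta$ is a weak-* limit, $m=\vartheta n$ solves the continuity equation with datum $n^0$. By (T1) it is represented by an admissible $\eta$.

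*Step 2: proof of (a).* Disintegrate $\eta=\int\eta^x\,d\eta_t(x)$ with respect to $\xi(t)$. Proposition 4, applied to $\pi=\int\eta^x\otimes\eta^x\,d\eta_t(x)$, shows that almost every $\eta^x$ is a Dirac mass. For $t=0$ this defines $X$. For general $t$ it gives a Borel left inverse of $X(t,\cdot)$.

If $\eta'$ is also admissible, the same argument for $\eta+\eta'$ shows that $\eta'=X_\#\eta_0'$. This proves (a). With (T1), it also shows that every solution $0\le m'\le Cn$ of the continuity equation equals $X(t)_\#m'(0)$.

*Step 3: proof of (b).* Put
$$y(t,x)=\frac{u^0}{n^0}(x)+\int_0^t\frac{\hat Au}{m}(s,X(s,x))\,ds,\qquad\tilde u(t)=X(t)_\#\big(y(t)n^0\big).$$
Then $|\tilde u|\le Cm$, and $u-\tilde u$ solves the homogeneous continuity equation with zero datum. For large $C$, Step 2 applies to $u_i-\tilde u_i+Cm\ge0$ and gives $u=\tilde u$. By injectivity, $(u/m)(t,X)=y$. Hence $\partial_ty=\hat A(t,X)y$, which is (3). ∎

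## 3. Proposition 4 for finite $\gamma$

As in [J2], the aim is to keep trajectories away from $\{p=0\}$. We use maximal regularity in place of Aronson–Bénilan estimates. Constants in this section may depend on $\gamma$ and on the pair. By (T4), $p$ is continuous for $t>0$.

**Lemma 5.**

(a) $(\gamma-1)\iint|\nabla p|^2\le\int p^0+\gamma\iint pR$.

(b) $\iint t\,(|\partial_tp|^2+|D^2\Psi(p)|^2)<\infty$ for every smooth $\Psi$ vanishing near $0$.

(c) There is a smooth $\Phi$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[2,\infty)$, such that $v_\varepsilon=\Phi(p/\varepsilon)$ satisfies
$$\int_{t_0}^T\!\!\int n\,|\partial_tv_\varepsilon+b\cdot\nabla v_\varepsilon|\le C(t_0)\,\varepsilon^{1/(2\gamma)}\qquad(t_0>0,\ 0<\varepsilon<1).$$

*Proof.* Regard the solution as living on a large torus. Approximate $n^0$ by smooth positive functions and $R$ by smooth functions, boundedly and a.e. The resulting solutions are smooth, positive and uniformly bounded. They converge to $n$ in $L^1$ by (T4) and Gronwall's lemma, and they satisfy
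$$\partial_tp=|\nabla p|^2+\gamma p(\Delta p+R).\tag{4}$$
We prove (a), (b), and (5)–(6) below uniformly for these solutions. All four pass to the limit by lower semicontinuity.

Integrating (4) gives (a).

For (b) we use a known computation [DP, J2]. Integration by parts gives $\int|\nabla p|^2\Delta p=\frac23\int p(|D^2p|^2-|\Delta p|^2)$. Testing (4) with $-\Delta p$ therefore yields
$$\frac12\frac d{dt}\int|\nabla p|^2+\frac23\int p|D^2p|^2+\Big(\gamma-\frac23\Big)\int p|\Delta p|^2=-\gamma\int pR\Delta p.$$
Apply Young's inequality, multiply by $t$ and use (a). This gives $\iint tp|D^2p|^2\le C$. Moreover, $\int|\nabla p|^4=-\int p\operatorname{div}(|\nabla p|^2\nabla p)$ implies $\int|\nabla p|^4\le C\int p^2|D^2p|^2$. Hence $\iint t|\nabla p|^4\le C$, and (b) follows.

For (c), define $\beta$ by $\beta(0)=0$ and $\beta'(n)=(1-n^\gamma/(2\varepsilon))_+$. Both $\beta(n)$ and $n\beta'(n)$ lie in $[0,(2\varepsilon)^{1/\gamma}]$, and
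$$\frac d{dt}\int\beta(n)=\frac1{2\varepsilon}\int_{\{p<2\varepsilon\}}n|\nabla p|^2+\int Rn\beta'(n).$$
Consequently
$$\iint_{\{\varepsilon/2<p<2\varepsilon\}}|\nabla p|^2\le C\varepsilon.\tag{5}$$

Define $q$ by $1/q=1-1/(4\gamma)$. Take $\Phi'$ supported in $[1-\delta,1+\delta]$, where $\delta<\frac12$ and $\delta C_q\le\frac12$. Let $\chi(t)$ be smooth, equal to $0$ for $t\le t_0/2$ and to $1$ for $t\ge t_0$. Set $z=\chi v_\varepsilon$. By (4), the function $G=\partial_tz-\gamma p\Delta z$ satisfies
$$|G|\le C+C\varepsilon^{-1}|\chi|\,|\nabla p|^2\,\mathbf 1_{\{\varepsilon/2<p<2\varepsilon\}}.$$
Thus $\|G\|_1\le C$ by (5), and $\|G\|_2\le C/\varepsilon$ by the $L^4$ bound. Interpolation gives $\|G\|_q\le C\varepsilon^{-1/(2\gamma)}$.

We have $|p-\varepsilon|\le\delta\varepsilon$ wherever $\Delta z\ne0$. So (T5) with $k=\gamma\varepsilon$ absorbs the term $\gamma(p-\varepsilon)\Delta z$, and
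$$\|\partial_t(\chi v_\varepsilon)\|_q\le C\varepsilon^{-1/(2\gamma)}.\tag{6}$$
By (5), also $\|b\cdot\nabla v_\varepsilon\|_1\le C$. The derivatives of $v_\varepsilon$ vanish a.e. where $n>(2\varepsilon)^{1/\gamma}$, and (c) follows. ∎

*Proof of Proposition 4 for $\gamma<\infty$.* For $\eta$-a.e. curve $\xi$, the point $x=\xi(0)$ is a Lebesgue point of $n^0$ with $n^0(x)>0$. Also $\dot\xi\in L^2$, so $|\xi(t)-x|\le C_\xi\sqrt t$.

By (T4), the rescalings $n(r^2t,x+rz)$ are locally equicontinuous in $\{t>0\}$. Every limit as $r\to0$ solves the equation without source and has constant initial trace $n^0(x)$, so it is that constant. Therefore $n(t,\xi(t))\to n^0(x)>0$ as $t\to0$.

Approximating $v_\varepsilon$ by smooth functions, uniformly and in $H^1((t_0,T)\times\mathbb R^d)$, we obtain
$$\int\operatorname*{osc}_{t\in[t_0,T]}v_\varepsilon(t,\xi(t))\,d\eta\le C\int_{t_0}^T\!\!\int n|\partial_tv_\varepsilon+b\cdot\nabla v_\varepsilon|\xrightarrow[\varepsilon\to0]{}0.$$
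So almost no curve with $p(t_0,\xi(t_0))>0$ later reaches $\{p=0\}$. Letting $t_0$ run through the rationals gives $\inf_{0<t\le T}p(t,\xi(t))>0$ for $\eta$-a.e. $\xi$.

It therefore suffices to consider pairs $(\xi,\zeta)$ that stay in $\{p>\varepsilon\}$, for a fixed $\varepsilon$. On this set $b=-\nabla\Psi(p)$ for a suitable $\Psi$ as in Lemma 5(b). Put $U=\mathcal M|D^2\Psi(p)|$, so that $\iint tU^2<\infty$. The pointwise maximal-function inequality for Sobolev functions shows that $r=|\xi-\zeta|$ satisfies
$$|\dot r|\le k(t)\,r,\qquad k(t)=C\big(U(t,\xi(t))+U(t,\zeta(t))\big).$$
For almost every pair $\int_0^Ttk^2\,dt<\infty$, and hence $\int_s^Tk\le C\sqrt{\log(T/s)}$.

If $r$ vanishes at a positive time, Gronwall's lemma gives $r\equiv0$. If $r(0)=0$, then for $0<s<t$,
$$r(t)\le C\sqrt s\,\exp\big(C\sqrt{\log(T/s)}\big),$$
and the right side tends to $0$ as $s\to0$. ∎

## 4. Hele-Shaw fronts are flat almost everywhere

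Now let $\gamma=\infty$ and $f=Rn$. Since $\nabla p=0$ a.e. on $\{p=0\}$, we have $nb=b$ and
$$\partial_tn=\Delta p+f,\qquad|f|\le M.$$
We start with familiar facts, proved here for arbitrary Darcy pairs.

**Lemma 6.** If $0\le\varphi\in L^2(0,T;H^1)$ and $\varphi(1-n)=0$, then
$$\iint\nabla p\cdot\nabla\varphi=\iint f\varphi.\tag{7}$$
Moreover $\Delta p\ge-M$ and $\partial_tn\ge-M$. For a.e. $t$, $\mu_t=\Delta p(t)$ is a measure with $\|\mu_t\|\le2M|B_L|$ and $\mu_t^s\ge0$.

*Proof.* For a.e. $t$ and either sign of $h$,
$$0\ge\int\big(n(t+h)-n(t)\big)\varphi(t)=\int_t^{t+h}\!\!\int\big(f(s)\varphi(t)-\nabla p(s)\cdot\nabla\varphi(t)\big)\,dx\,ds.$$
Divide by $h$, integrate in $t$, and let $h\to0^\pm$ to obtain (7).

Now take $\varphi=\psi\min(p/\varepsilon,1)$ with $0\le\psi\in C_c^\infty$, discard the nonnegative term containing $|\nabla p|^2$, and let $\varepsilon\to0$. This gives $\Delta p\ge-f\mathbf 1_{p>0}$, so $\partial_tn\ge f\mathbf 1_{p=0}$. Finally, $\mu_t$ is supported in $B_L$ and has integral zero. ∎

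At a fixed time, call a ball $B_r(x_0)$ *$\varepsilon$-flat* if there are $V>0$, $a\in[0,1]$ and a unit vector $e$ such that, with $H=\{z:(z-x_0)\cdot e>0\}$,
$$\Big\langle V^{-1}|b+Ve\mathbf 1_H|+|n-a-(1-a)\mathbf 1_H|\Big\rangle_{B_r(x_0)}<\varepsilon.\tag{8}$$
The parameters, including the direction $e$, may depend on $r$.

**Proposition 7.** For a.e. $t$, for $\mu_t^s$-a.e. $x$ and for every $\varepsilon>0$, all sufficiently small balls $B_r(x)$ are $\varepsilon$-flat.

*Proof.* For $s\le t$ put $w_{s,t}=\int_s^tp\,d\tau\ge0$. Then
$$\Delta w_{s,t}=n(t)-n(s)-\int_s^tf.\tag{9}$$
So $w_{s,t}$ is bounded in $W^{2,q}$ for every $q<\infty$, and is jointly continuous in $(s,t,x)$. For every $s<t$,
$$n(t)\ge1-M(t-s)\ \text{ a.e. on }\{w_{s,t}>0\},\qquad|n(t)-n(s)|\le M(t-s)\ \text{ a.e. on }\{w_{s,t}=0\}.\tag{10}$$
The first assertion follows from $p(1-n)=0$ and $\partial_tn\ge-M$. The second holds because $D^2w_{s,t}=0$ a.e. on the zero set.

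Define $\tau_s(y)=\max\{t\in[s,T]:w_{s,t}(y)=0\}$.

**Step 1: good points.** There is a Borel set of full Lebesgue measure whose points $x$ have the following four properties.

1. The point $x$ is a Lebesgue point of $n(s)$ for every rational $s$, and the Lebesgue values $n(s,x)+Ms$ are nondecreasing in $s$. Taking one-sided limits along the rationals defines a BV function $n_x$ of time, and $n_x=n(\cdot,x)$ a.e.
2. We have $w_{s,t}(x)=\int_s^tp(\tau,x)\,d\tau$ for all $s<t$, and $p(\cdot,x)(1-n_x)=0$ a.e.
3. If $s<s'$ are rational and $w_{s,s'}(x)=0$, then $w_{s,s'}(x+z)=o(|z|^2)$ and $|n(s',x)-n(s,x)|\le M(s'-s)$.
4. For rational $s$, both $\{\tau_s\le\tau_s(x)\}$ and $\{\tau_s\ge\tau_s(x)\}$ have positive upper density at $x$.

Properties 1 and 2 follow from Lemma 6, weak continuity and Fubini's theorem. Property 3 follows from (10) and the a.e. twice differentiability of $W^{2,q}$ functions for $q>d$.

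Property 4 holds for any Borel function $\tau$. Indeed, in a dyadic cube $Q$, the points $x$ with $|Q\cap\{\tau\le\tau(x)\}|\le\varepsilon|Q|$ form a set of measure at most $\varepsilon|Q|$. By Fatou's lemma along the dyadic generations, the points where $\{\tau\le\tau(x)\}$ has density zero have measure at most $\varepsilon$ in each unit dyadic cube. Let $\varepsilon\to0$, and repeat for $-\tau$.

**Step 2: the singular part lives on jumps.** Let
$$\mathcal J=\{(t,x):x\text{ is good and }n_x(t-)<1=n_x(t+)\}.$$
Fix a good $x$. We always have $n_x(t-)\le n_x(t+)$. If $n_x(t+)<1$, then $n_x<1$ near $t$, so $n_x$ is $M$-Lipschitz near $t$ by properties 2 and 3. The set $\{t:n_x(t-)=n_x(t+)=1\}$ is $|Dn_x|$-null, because the diffuse derivative of a BV function vanishes on level sets [AFP, Proposition 3.92].

Since $\partial_tn=Dn_x\otimes dx$, it follows that $\mu_t\,dt\le2M\,dx\,dt$ outside $\mathcal J$. Thus, for a.e. $t$, $\mu_t^s$ is concentrated on the slice $\mathcal J_t$.

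Fix such a time $t$ at which, in addition, $p(t)\in H^1$, $p(t)(1-n(t))=0$, and the conclusions of Lemma 6 hold. Discarding countably many times, assume also that $|\{\tau_s=t\}|=0$ for all rational $s$.

**Step 3: blow-ups solve the obstacle problem.** Fix $x\in\mathcal J_t$ and set $a=n_x(t-)<1$. Choose a rational $s<t$ such that $n_x<1$ on $(s,t)$ and
$$\max\{a,n(s,x)\}+M(t-s)<1.\tag{11}$$
Write $w=w_{s,t}$. By property 2, $w(x)=0$. Moreover $\tau_s(x)=t$, since otherwise property 3 would make $n_x$ continuous at $t$. By property 4 and the choice of $t$,
$$\{w>0\}\text{ and }\{w=0\}\text{ both have positive upper density at }x.\tag{12}$$

Put $w^r(z)=r^{-2}w(x+rz)$ and $n^r(z)=n(t,x+rz)$. Harnack's inequality and (9) give $w^r\le C|z|^2$. Hence any sequence $r\to0$ has a subsequence along which $w^r\to W$ in $C^1_{\rm loc}$ and weakly in $W^{2,q}_{\rm loc}$, and $n^r\to\hat n$ weakly-*.

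For rational $s'\in(s,t)$, property 3 shows that the rescalings of $w_{s',t}=w-w_{s,s'}$ have the same limit $W$. So (9) and (10) give
$$|\Delta W-\hat n+n(s',x)|\le M(t-s'),\qquad\hat n\ge1-M(t-s')\ \text{ on }\{W>0\}.$$
Let $s'\uparrow t$, and recall that $\Delta W=0$ a.e. on $\{W=0\}$. We obtain
$$\Delta W=(1-a)\mathbf 1_{W>0},\qquad\hat n=a+(1-a)\mathbf 1_{W>0}.$$
The convergence $n^r\to\hat n$ is in fact strong in $L^1_{\rm loc}$. This is because $n^r\le1$, while $n(t)\ge n(s')-M(t-s')$ for all $s'$ implies $(a-n^r)_+\to0$ in $L^1_{\rm loc}$.

**Step 4: every blow-up is a half-space solution.** Let $\phi(r)=\mathcal W(1,w^r)$, with $c=1-a$ in (T3). The function $\phi$ is continuous and bounded. If $w^{r_j}\to W$, then $\phi(\lambda r_j)\to\mathcal W(\lambda,W)$ locally uniformly in $\lambda>0$.

We claim that $\phi(0+)$ exists. Otherwise choose $\liminf\phi<\ell<\ell'<\limsup\phi$ with $\ell\notin\{0,\omega,2\omega\}$. There are radii $r_j'<r_j\to0$ with
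$$\phi(r_j')=\ell',\qquad\phi(r_j)=\ell,\qquad\phi\ge\ell\ \text{ on }[r_j',r_j].$$
Pass to a subsequence with $w^{r_j}\to W$ and $r_j'/r_j\to\lambda_0$. If $\lambda_0>0$, then $\mathcal W(\lambda_0,W)=\ell'>\ell=\mathcal W(1,W)$, contradicting monotonicity. If $\lambda_0=0$, monotonicity forces $\mathcal W(\cdot,W)\equiv\ell$ on $(0,1]$, contradicting the choice of $\ell$. This proves the claim.

Thus all blow-ups are homogeneous and belong to the same one of the three classes in (T3).

- If all are zero, then $n^r\to a$ in $L^1(B_1)$. This contradicts (10)–(12) on $\{w>0\}$.
- If all are nonzero polynomials, then $n^r\to1$ in $L^1(B_1)$. This contradicts (10)–(12) on $\{w=0\}$, since $x$ is a Lebesgue point of $n(s)$.

So for every blow-up, $\{W>0\}$ is a half-space $H=\{z\cdot e>0\}$.

**Step 5: the pressure.** By differentiation of measures, $\mu_t^s$-a.e. $x\in\mathcal J_t$ satisfies
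$$r^{-d}\mu_t^s(B_r(x))\to\infty,\qquad|\mu_t|\big(B_r(x)\cap\{w_{s,t}>0\}\big)=o\big(\mu_t^s(B_r(x))\big)\tag{13}$$
for every rational $s$ with $w_{s,t}(x)=0$. Fix such an $x$.

The function $\tilde p(z)=p(t,x+z)+M|z|^2/(2d)$ is nonnegative and subharmonic, so $F(r)=\langle\tilde p\rangle_{B_r}$ is nondecreasing. Testing $\Delta\tilde p$ with a cutoff gives
$$\mu_t^s(B_{\lambda r}(x))\le C_\lambda r^{d-2}F(r)\qquad(0<\lambda<1).\tag{14}$$
In particular $F(r)/r^2\to\infty$. Put $p^r(z)=\tilde p(rz)/F(r)$.

Suppose that $p^r$ is bounded in $L^1(B_k)$ along a sequence $r\to0$. By compactness of subharmonic functions, a subsequence converges in $W^{1,1}_{\rm loc}(B_k)$ to a subharmonic $P\ge0$. We may assume that $w^r$ and $n^r$ converge as in Steps 3–4, with half-space $H$. Then:

- $P=0$ a.e. outside $H$, because $p^r(1-n^r)\le C_kr^2/F(r)\to0$.
- $P$ is harmonic in $H\cap B_k$. Indeed, compact subsets of $H\cap B_k$ eventually lie in $\{w^r>0\}$, so their $\Delta p^r$-mass tends to zero by (13) and (14).

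Nonnegative subharmonic functions belong to $H^1_{\rm loc}$. Hence $P$ has zero trace on $\partial H$, and its odd reflection is harmonic in $B_k$. Poisson's formula for the reflection on $B_{3k/4}$ shows that, on $B_{k/2}$, $P$ is comparable to a multiple of $(z\cdot e)_+$, with constants depending only on $d$. For $k=1$ this gives
$$\langle P\rangle_{B_{1/2}}\le L_0\langle P\rangle_{B_{1/4}},\qquad L_0=L_0(d).$$

Set $L_1=\max(8,2L_0)$. For all sufficiently small $r$,
$$F(r)\le L_1F(r/2)\quad\Longrightarrow\quad F(r/2)\le L_1F(r/4).$$
Otherwise some limit $P$ on $B_1$ would satisfy both $\langle P\rangle_{B_{1/2}}\ge1/L_1$ and $\langle P\rangle_{B_{1/2}}\ge L_1\langle P\rangle_{B_{1/4}}$, which is impossible.

The premise holds for arbitrarily small $r$, because $F(r)/r^2\to\infty$. By induction and monotonicity, $F(2r)\le L_1^2F(r)$ for all small $r$. So $p^r$ is bounded in $L^1(B_k)$ for every $k$.

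Every limit $P$ is therefore defined on $\mathbb R^d$ and has $\langle P\rangle_{B_1}=1$. It grows at most linearly, by the comparability above. Liouville's theorem gives $P=c_d(z\cdot e)_+$ with $c_d>0$. Thus every sequence $r\to0$ has a subsequence along which the left side of (8) tends to zero, with $V=c_dF(r)/r$. ∎

## 5. Proposition 4 for $\gamma=\infty$

Fix a smooth radial probability density $\rho$ that is positive on $B_2$ and zero elsewhere. Put
$$\bar n(t,x,r)=\int\rho(z)\,n(t,x+rz)\,dz\in[0,1].$$
For $x\ne y$ and $r=|x-y|$, suppressing $t$, define
$$S(x,y)=\frac{(b(x)-b(y))\cdot(x-y)}{r^2},$$
$$E(x,y)=\frac1r\int\nabla\rho(z)\cdot\big(b(x+rz)-b(x)\big)\,n(x+rz)\,dz-S(x,y)\int\operatorname{div}(z\rho(z))\,n(x+rz)\,dz.$$
Let $\xi,\zeta$ be integral curves and $r=|\xi-\zeta|$. The equation for $n$ and the chain rule give, at a.e. time with $r>0$,
$$\frac d{dt}\log r=S(\xi,\zeta),\qquad\Big|\frac d{dt}\bar n(t,\xi,r)-E(\xi,\zeta)\Big|\le M.\tag{15}$$

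Let $h(\alpha)=\int_{\{z_1=\alpha\}}\rho\,d\mathcal H^{d-1}$, and choose $h_0\in(0,1]$ with $h\ge h_0$ on $[-\frac32,\frac32]$. Given $\kappa\in(0,1)$, set
$$\Lambda=\frac1{\kappa h_0},\qquad J=S_++(S+\Lambda E)_-,$$
with $J=0$ on the diagonal. By (15), $J$ controls both the increase of $\log r$ and the decrease of $\log r+\Lambda\bar n$.

**Lemma 8.** Fix a time at which Lemma 6 and Proposition 7 apply and $b\in L^2$, and write $\mu=\mu_t$. If $\Pi$ is a measure on $\mathbb R^d\times\mathbb R^d$ with both marginals at most $n\,dx$, then
$$\limsup_{\lambda\to\infty}\lambda\,\Pi(J>\lambda)\le C\kappa\|\mu\|.$$
Here and in the proof, $C$ and the constants in $O(\cdot)$ depend only on $d$ and $\rho$.

*Proof.* All pointwise statements below concern points outside a Lebesgue null set.

**Step 1: general bounds.** For a compactly supported finite measure $\nu$, let $b_\nu=-\nabla\Gamma*\nu$. In particular $b=b_\mu$. We have
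$$\langle|b_\nu-b_\nu(z)|\rangle_{B_s(z)}\le Cs\,\mathcal T\nu(z),\qquad|\langle b_\nu\rangle_{B_s(z)}-b_\nu(z)|\le Cs\,\mathcal M\nu(z).\tag{16}$$
To see this, split $\nu$. The part in $B_{2s}(z)$ contributes at most $Cs\mathcal M\nu(z)$ to both $|b_\nu(z)|$ and $\langle|b_\nu|\rangle_{B_s(z)}$. The remainder generates a field harmonic in $B_{2s}(z)$. Its gradient at $z$ is a truncated singular integral, and its second derivatives on $B_s(z)$ are at most $C\mathcal M\nu(z)/s$. Taylor's formula and the mean value property give (16).

Put $D(z,s)=s^{-1}\langle|b-b(z)|\rangle_{B_s(z)}$. Averaging over $B_r(x)$ to bound $|b(x)-b(y)|$, we find
$$J(x,y)\le C\Lambda\big(D(x,2r)+D(y,2r)\big),\qquad D(z,s)\le C\min\big\{\mathcal T\mu(z),\ \mathcal Mb(z)/s\big\}.\tag{17}$$

Next suppose that $B_\ell(x_0)$ is $\varepsilon$-flat, that $B_s(z)\subset B_\ell(x_0)$, that $\operatorname{dist}(z,\partial H)\le s/2$, and that $\varepsilon\le c_0(s/\ell)^d$ for a small $c_0=c_0(d)$. Then
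$$Vs^{d-1}\le C|\mu|(B_s(z)).\tag{18}$$
Indeed, a cutoff $\psi$ supported in $B_s(z)$ and equal to $1$ on $B_{3s/4}(z)$ satisfies
$$\int\psi\,d\mu=\int\nabla\psi\cdot b=V\int_{\partial H}\psi+O(\varepsilon V\ell^d/s).$$
Taking the whole ball in (18) gives
$$V/\ell\le C\mathcal M\mu\quad\text{throughout }B_\ell(x_0).\tag{19}$$

**Step 2: a uniformly flat set.** Take $\theta\in(0,\frac12)$ small in terms of $\kappa$ and $d$, and put $\varepsilon=\theta^{d+1}$. By Proposition 7 and Egorov's theorem along dyadic radii, there are a compact set $K$ and $r_0>0$ such that:

- $\mu^s(\mathbb R^d\setminus K)\le\theta$;
- $B_\ell(x_0)$ is $\varepsilon$-flat for all $x_0\in K$ and $\ell\le r_0$.

Write $\sigma=\mu^s|_K$ and $\nu=\mu-\sigma$, so that $\|\nu^s\|\le\theta$. Define, with $\sup\emptyset=0$,
$$U(z)=\sup\Big\{\inf_B\mathcal M\mu:\ B\text{ a ball centred at }z,\ \langle n\rangle_B\le2\kappa\Big\}.$$
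By Besicovitch's covering theorem, $\{U>\lambda\}$ is covered by such balls with bounded overlap, all contained in $\{\mathcal M\mu>\lambda\}$. Its outer $n\,dx$-measure is therefore at most $C\kappa\|\mu\|/\lambda$.

We shall prove that $J(x,y)\le\Theta(x)+\Theta(y)$, where
$$\Theta=C\Lambda(\theta\mathcal M\mu+\mathcal T\nu)+CU+C'(1+\mathcal Mb)\tag{20}$$
and $C'$ may depend on $r_0$, $\Lambda$ and $\|\mu\|$. This implies the lemma. Indeed, $\mathcal Mb\in L^2$, so (T2) gives
$$\limsup_{\lambda\to\infty}\lambda\,\Pi(J>\lambda)\le C\Lambda\theta(\|\mu\|+1)+C\kappa\|\mu\|,$$
and we let $\theta\to0$.

If $r=|x-y|>r_0/12$, the bound (20) follows from (17). So assume $r\le r_0/12$.

**Step 3: pairs with $\operatorname{dist}(x,K)\ge10r$.** Let $z\in\{x,y\}$ and $\ell=\operatorname{dist}(z,K)\ge9r$. By (16),
$$D(z,2r)\le C\mathcal T\nu(z)+\sup_{B_{\ell/4}(z)}|\nabla b_\sigma|.$$
If $\ell\ge r_0/2$, or if $K$ is empty, the last term is at most $C\|\mu\|r_0^{-d}$.

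Otherwise use the flat ball $B_{2\ell}(x_0)$, where $x_0\in K$ is nearest to $z$. Since $b_\sigma$ is harmonic in $B_\ell(z)$, the interior gradient estimate and (16) give, for any constant vector $v$,
$$\sup_{B_{\ell/4}(z)}|\nabla b_\sigma|\le\frac C\ell\langle|b-v|\rangle_{B_{\ell/2}(z)}+C\mathcal T\nu(z).$$

- If $B_{\ell/2}(z)$ misses $\partial H$, choose $v=0$ or $v=-Ve$ according to its side. By (8) and (19), the first term is at most $C\varepsilon V/\ell\le C\theta\mathcal M\mu(z)$.
- If it meets $\partial H$, choose $v=0$. The first term is at most $CV/\ell$. Since $\mu=\nu$ on $B_\ell(z)$, (18) gives $V/\ell\le C\mathcal M\nu(z)$.

Together with (17), this proves (20) for these pairs.

**Step 4: pairs with $\operatorname{dist}(x,K)<10r$.** Let $x_0\in K$ be nearest to $x$, and use the flat ball $B_{12r}(x_0)\supset B_{2r}(x)$. For $z\in\{x,y\}$ set
$$\alpha_z=\frac{(z-x_0)\cdot e}r,\qquad\beta_z=\langle\mathbf 1_H\rangle_{B_{\theta r}(z)}.$$
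Then $|\alpha_x-\alpha_y|\le1$. The number $\beta_z$ is a nondecreasing function of $\alpha_z$, equal to $0$ for $\alpha_z\le-\theta$ and to $1$ for $\alpha_z\ge\theta$. Hence
$$k=(\beta_x-\beta_y)(\alpha_x-\alpha_y)\in[0,1],\qquad k>0\ \Longrightarrow\ |\alpha_x|\le1+\theta.\tag{21}$$

Put $\mathfrak m=\mathcal M\mu(x)+\mathcal M\mu(y)$. By (19), $V/r\le C\mathfrak m$. The second estimate in (16), together with (8) and $\varepsilon\theta^{-d}=\theta$, gives
$$b(z)=-V\beta_ze+O(\theta r\mathfrak m)\qquad(z=x,y).$$
Therefore
$$S=-\frac Vrk+O(\theta\mathfrak m),\qquad\text{so}\qquad S_+\le C\theta\mathfrak m.\tag{22}$$

To compute $E$, replace $nb$ by $-Ve\mathbf 1_H$ and $n$ by $a+(1-a)\mathbf 1_H$ inside the integrals. Both $\nabla\rho$ and $\operatorname{div}(z\rho)$ have integral zero, and
$$\int_{\{z\cdot e>-\alpha\}}e\cdot\nabla\rho=-h(\alpha),\qquad\int_{\{z\cdot e>-\alpha\}}\operatorname{div}(z\rho)=\alpha h(\alpha).$$
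By (8) and the formulas for $b(x)$ and $S$, we obtain
$$E=\frac Vrh(\alpha_x)\big[1-(1-a)(\beta_x-k\alpha_x)\big]+O(\theta\mathfrak m).$$

We have $\beta_x-k\alpha_x\le1+\theta$. This is immediate if $\alpha_x\ge-\theta$. If $\alpha_x<-\theta$, then $\beta_x=0$ and (21) applies. By (21) we also have $h(\alpha_x)\ge h_0k$. Thus $E\ge ah_0kV/r-C\theta\mathfrak m$, and
$$S+\Lambda E\ge\Big(\frac a\kappa-1\Big)\frac Vrk-C\Lambda\theta\mathfrak m.\tag{23}$$
If $a\ge\kappa$ or $k=0$, then (22) and (23) prove (20).

Finally suppose that $a<\kappa$ and $k>0$. It suffices to bound $V/r$. One of the points $z\in\{x,y\}$ has $\alpha_z<\theta$.

- If $|\alpha_z|\le\theta$, then (18) with $s=2\theta r$ gives $V/r\le C\theta\mathcal M\mu(z)$.
- If $\alpha_z<-\theta$, then $B_{\theta r}(z)$ misses $H$. So $\langle n\rangle_{B_{\theta r}(z)}\le a+C\theta\le2\kappa$, and (19) gives $V/r\le CU(z)$.

This proves (20) in all cases. ∎

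*Proof of Proposition 4 for $\gamma=\infty$.* Multiplying $\pi$ by a constant, assume $\eta_t\le n(t)\,dx$. Let $\pi_t$ be the image of $\pi$ under $(\xi,\zeta)\mapsto(\xi(t),\zeta(t))$. For $\delta<\frac12$ put
$$I_\delta(t)=\int_{\{|x-y|\ge\delta\}}J\,d\pi_t.$$
By (17), (T2) and Lemma 6, for a.e. $t$,
$$\pi_t(J>\lambda)\le\frac{C_\kappa}\lambda,\qquad\pi_t\big(J>\lambda,\ |x-y|\ge\delta\big)\le\frac{C_\kappa\|b(t)\|_2^2}{\lambda^2\delta^2},$$
with $C_\kappa$ independent of $t$. The second bound gives
$$I_\delta(t)\le\int_0^{\delta^{-2}}\pi_t(J>\lambda)\,d\lambda+C_\kappa\|b(t)\|_2^2.$$
By the first bound, $I_\delta(t)/\log(1/\delta)$ has an integrable majorant independent of $\delta$. Lemma 8 and Fatou's lemma now yield
$$\limsup_{\delta\to0}\frac1{\log(1/\delta)}\int_0^TI_\delta\,dt\le C\kappa\,TM|B_L|,\tag{24}$$
where $C$ does not depend on $\kappa$.

Consider a pair of curves with $\min r=0$ and $\max r\ge\varrho>\delta$. There is a time interval on which $r\ge\delta$ and $r$ passes from $\delta$ to $\varrho$, or from $\varrho$ to $\delta$. In the first case integrate (15) for $\log r$, and in the second for $\log r+\Lambda\bar n$. In both cases
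$$\log\frac\varrho\delta\le\int_0^TJ(\xi,\zeta)\,\mathbf 1_{r\ge\delta}\,dt+\Lambda(1+MT).$$
Integrate over these pairs, divide by $\log(1/\delta)$ and use (24). Their $\pi$-measure is at most $C\kappa TM|B_L|$. Let $\kappa\to0$, and then $\varrho\to0$. ∎

This completes the proofs of Theorem 2 and Corollary 3.

## 6. Proof of Theorem 1

Put $f_\gamma=\sum_jg_j(p_\gamma)u_{\gamma,j}=R_\gamma n_\gamma$, with $R_\gamma=0$ where $n_\gamma=0$.

**Step 1: uniform bounds.** We have $R_\gamma\le M_0:=1+\max_j|g_j(0)|$. As in [PQV], we use a barrier. With $k=M_0/(2d)$, let
$$\bar p=k(\varrho^2e^{4kt}-|x|^2)_+.$$
On its positivity set, $\partial_t\bar p\ge|\nabla\bar p|^2$ and $\Delta\bar p+M_0=0$. So $\bar p^{1/\gamma}$ is a supersolution for every $\gamma$. For $\varrho$ large, (T4) and Gronwall's lemma give $p_\gamma\le\bar p$.

Thus $u_\gamma$, $p_\gamma$ and $R_\gamma$ are uniformly bounded and supported in a fixed ball. By Lemma 5(a), $p_\gamma$ is bounded in $L^2(0,T;H^1)$, so $\partial_tu_\gamma$ is bounded in $L^2(0,T;H^{-1})$. Along a subsequence,
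$$u_\gamma\to u\ \text{ in }C([0,T];H^{-1}),\qquad p_\gamma\rightharpoonup p\ \text{ in }L^2(0,T;H^1).$$
We may also assume that $\psi(p_\gamma)$ has a weak-* limit $\overline{\psi(p)}$ for every continuous $\psi$.

**Step 2: the pressure.** This step is the energy argument of [LX, J1, D]. By $H^{-1}$–$H^1$ duality,
$$u_\gamma\psi(p_\gamma)\rightharpoonup u\,\overline{\psi(p)}$$
for $\psi\in C^1$, and hence for continuous $\psi$ by uniform approximation.

We have $\limsup\|n_\gamma\|_\infty\le1$, and $p_\gamma(1-n_\gamma)\to0$ uniformly. Hence $n\le1$ and $p(1-n)=0$. Since $n_\gamma\nabla p_\gamma=\frac\gamma{\gamma+1}\nabla(n_\gamma p_\gamma)$, the limit satisfies
$$\partial_tn=\Delta p+f,\qquad f=\sum_ju_j\,\overline{g_j(p)}.$$
So $(n,p)$ is a Darcy pair of exponent $\infty$.

As $g_j$ is nonincreasing, $(p_\gamma-p)(g_j(p_\gamma)-g_j(p))\le0$. In the limit this gives $\overline{pg_j(p)}\le p\,\overline{g_j(p)}$. Lemma 5(a), and then (7) with $\varphi=p$, yield
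$$\limsup\iint|\nabla p_\gamma|^2\le\sum_j\iint u_j\,\overline{pg_j(p)}\le\iint fp=\iint|\nabla p|^2.$$
Therefore $p_\gamma\to p$ strongly in $L^2(0,T;H^1)$, and we can pass to the limit in (1). The complementarity relation is (7) with $\varphi=p\psi$, where $0\le\psi\in C_c^\infty$.

**Step 3: the composition does not oscillate.** With $|\cdot|$ the Euclidean norm on $\mathbb R^N$, define
$$\Sigma(p,v)=\lambda|v|-\frac{v\cdot A(p)v}{|v|},\qquad\Sigma(p,0)=0.$$
For $\lambda$ large, $\Sigma(p,\cdot)$ is nonnegative and convex on the nonnegative orthant, for all $p$ in the relevant bounded range. Indeed, the Hessian of the second term annihilates $v$ and is $O(1/|v|)$. The Hessian of $|v|$ is $1/|v|$ times the projection onto $v^\perp$.

Apply Theorem 2(b) with $\hat A=A(p)$. Differentiate the norm of the right side of (3) in time and integrate against $n^0$. This gives, for every $t$,
$$e^{-\lambda t}\int|u(t)|+\int_0^te^{-\lambda s}\int\Sigma(p,u)\,dx\,ds=\int|u^0|.\tag{25}$$
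The same identity holds for each $(u_\gamma,p_\gamma)$.

Let $t_\gamma\to t$ and $v_\gamma=u_\gamma(t_\gamma)$, so that $v_\gamma\rightharpoonup u(t)$. Since $p_\gamma$ converges strongly and $\Sigma(p,\cdot)$ is convex, the double integral in (25) is lower semicontinuous along the sequence. The initial data converge strongly. Comparing the two identities gives
$$\limsup\int|v_\gamma|\le\int|u(t)|.$$

Set $\hat u=u(t)/|u(t)|$ and $c=u/n$, both taken to be zero in vacuum. Then $\int(|v_\gamma|-\hat u\cdot v_\gamma)\to0$. The inequality
$$\big|v_\gamma-|v_\gamma|\hat u\big|^2\le2|v_\gamma|\big(|v_\gamma|-\hat u\cdot v_\gamma\big)$$
shows that $v_\gamma-|v_\gamma|\hat u\to0$ in $L^2$. The linear maps $v\mapsto v-(\sum_iv_i)\,c(t,x)$ are uniformly bounded and annihilate $\hat u(x)$. Therefore
$$u_\gamma(t_\gamma)-n_\gamma(t_\gamma)\,c(t)\to0\quad\text{in }L^1.\tag{26}$$

**Step 4: the total density does not oscillate.** Take $t_\gamma=t$ in (26) and use dominated convergence in time. We get
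$$f_\gamma-Rn_\gamma\to0\ \text{ in }L^1((0,T)\times\mathbb R^d),\qquad R=\sum_jg_j(p)c_j.$$
Apply (T4) to $n_\gamma$ and its spatial translate by $y$, and then Gronwall's lemma:
$$\sup_t\|n_\gamma(t,\cdot+y)-n_\gamma(t)\|_1\le C\|n^0(\cdot+y)-n^0\|_1+C\|R(\cdot,\cdot+y)-R\|_1+o(1).$$
Here $o(1)\to0$ as $\gamma\to\infty$, uniformly in $y$. By the Riesz–Kolmogorov theorem, $n_\gamma(t_\gamma)$ is precompact in $L^1$, so it converges strongly to its weak limit $n(t)$.

With (26), this gives $u_\gamma(t_\gamma)\to u(t)$ in $L^1$ whenever $t_\gamma\to t$. Hence $u$ is continuous into $L^1$ and the convergence is uniform on $[0,T]$. For fixed $\gamma$, the translation estimate from (T4) shows that $n_\gamma\in C([0,T];L^1)$, and (25) with the argument for (26) then gives $u_\gamma\in C([0,T];L^1)$. The uniform $L^\infty$ bound extends the convergence to every $L^q$ with $q<\infty$. ∎

## References

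[A] L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, *Invent. Math.* 158 (2004).

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, Birkhäuser, 2008.

[BC] F. Bouchut, G. Crippa, Lagrangian flows for vector fields with gradient given by a singular integral, *J. Hyperbolic Differ. Equ.* 10 (2013).

[BJ] D. Bresch, P.-E. Jabin, Global existence of weak solutions for compressible Navier–Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, *Ann. of Math.* 188 (2018).

[BPPS] F. Bubba, B. Perthame, C. Pouchol, M. Schmidtchen, Hele-Shaw limit for a system of two reaction-(cross-)diffusion equations for living tissues, arXiv:1901.01692.

[CDL] G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna–Lions flow, *J. Reine Angew. Math.* 616 (2008).

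[CKM] C. Collins, I. Kim, S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.

[D] N. David, Phenotypic heterogeneity in a model of tumor growth: existence of solutions and incompressible limit, arXiv:2204.05590.

[DiB] E. DiBenedetto, Continuity of weak solutions to a general porous medium equation, *Indiana Univ. Math. J.* 32 (1983).

[DK] B. Dahlberg, C. Kenig, Non-negative solutions of the porous medium equation, *Comm. Partial Differential Equations* 9 (1984).

[DP] N. David, B. Perthame, Free boundary limit of a tumor growth model with nutrient, *J. Math. Pures Appl.* 155 (2021).

[J1] M. Jacobs, Existence of solutions to reaction cross diffusion systems, arXiv:2107.12412.

[J2] M. Jacobs, Lagrangian solutions to the porous media equation and reaction diffusion systems, arXiv:2208.01792.

[LSU] O. Ladyzhenskaya, V. Solonnikov, N. Uraltseva, *Linear and Quasilinear Equations of Parabolic Type*, AMS, 1968.

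[LX] J.-G. Liu, X. Xu, Existence and incompressible limit of a tissue growth model with autophagy, *SIAM J. Math. Anal.* 53 (2021).

[MPQ] A. Mellet, B. Perthame, F. Quirós, A Hele-Shaw problem for tumor growth, *J. Funct. Anal.* 273 (2017).

[N] Q.-H. Nguyen, Quantitative estimates for regular Lagrangian flows with BV vector fields, *Comm. Pure Appl. Math.* 74 (2021).

[PQV] B. Perthame, F. Quirós, J. L. Vázquez, The Hele-Shaw asymptotics for mechanical models of tumor growth, *Arch. Ration. Mech. Anal.* 212 (2014).

[PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS, 2012.

[S] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[V] J. L. Vázquez, *The Porous Medium Equation: Mathematical Theory*, Oxford, 2007.
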